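\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\un}{\underline}
\newcommand{\pb}{{}^{p}b}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Spherical Walls and Superexponential Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all large $N$, the $p$-canonical basis of the symmetric group $S_N$ differs from the Kazhdan--Lusztig basis for every prime $p\le N^{N/3000}$. It follows that no bound exponential in the Coxeter number makes Lusztig's conjecture true.
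\end{abstract}

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group with Coxeter number $h$, over an algebraically closed field of characteristic $p$. Lusztig's conjecture \cite{Lus} predicts the characters of the simple $G$-modules. For each root system it is a theorem once $p$ is large enough (see \cite{AJS} and the account in \cite{Wil17}), and the basic remaining question is how large $p$ has to be. Fiebig \cite{Fie} found an explicit but enormous sufficient bound. For a long time a bound linear in $h$ was expected. Williamson \cite{Wil17} disproved this, and the appendix to his paper, joint with Kontorovich and McNamara, shows that any valid bound for $SL_N$ grows at least exponentially in $N$. To our knowledge this is the best lower bound to date, and it has remained open whether some bound $c^h$ suffices. We show that none does.

The obstruction lies in the finite Weyl group. Call a prime $p$ \textit{exceptional} for $S_N$ if the $p$-canonical basis $\{\pb_w\}$ of the Hecke algebra of $S_N$ differs from the Kazhdan--Lusztig basis $\{b_w\}$. These are the primes which occur as torsion in the stalks or costalks of integral intersection cohomology complexes of Schubert varieties in $SL_N/B$ (see \cite{Wil12, Wil17}). Set
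\[
T(N):=\bigl(2^{-48}N\bigr)^{N/2816},
\]
so that $T(N)\ge N^{N/3000}$ for all large $N$. There are two main results. The first concerns the Hecke category.

\begin{thm}\label{result1}
Let $N\ge 2^{48}$. Then every prime $p\le T(N)$ is exceptional for $S_N$.
\end{thm}

\noindent In particular every prime $p$ is exceptional for some $S_N$ with $N=O(\log p/\log\log p)$. The second result follows from the first by a theorem of Soergel.

\begin{thm}\label{result2}
Let $N\ge 2^{48}$. Lusztig's conjecture fails for $SL_N$ in every characteristic $p$ with $2N\le p\le T(N)$. Hence there is no constant $c$ such that the conjecture holds whenever $p>c^h$.
\end{thm}

\noindent The construction is explicit and needs no analytic number theory. We have not tried to optimize the constants. We also do not determine the true order of growth, since Fiebig's bound is far larger than $T(N)$.

\subsection{Walls and networks}

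Our method comes from the diagrammatic spherical category, constructed by Elias \cite{Eli} in type $A$ and by Fell \cite{Fell} in general. Its diagrams have a wall, which absorbs the strands coloured by a subset $J$ of the simple reflections. Fell describes its morphisms by \textit{coset strolls} in $W_J\backslash W$. A step which does not change the coset is labelled $X$, and the corresponding strand can be slid across the diagram and plugged into the wall. When such a diagram is composed with its mirror image, each plugged strand acts as a Demazure operator. So a coset stroll can be read as a program which operates on polynomials.

We take $W_J$ to be a product of a large number of small symmetric groups, which we call \textit{blocks}. The coset stroll moves the blocks past one another, and neighbouring blocks can interact. We call such a program a \textit{network}. Under a rigidity condition, its output is a $1\times 1$ intersection form. To keep the proofs independent of \cite{Fell}, we model the wall inside the nil Hecke ring and use a formula of He and Williamson \cite{HW}.

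The closest earlier work is \cite{Wil17}, from which we take the strategy of producing $1\times1$ intersection forms and the idea of computing with Demazure operators on linear polynomials. In our language, Williamson's expressions have one block of size greater than one, and every other strand is used for a single multiplication. This allows $O(N)$ operations in $S_N$. We arrange the blocks in a butterfly network, so that strands are reused and the number of operations has order $N\log N$. When all blocks are single strands, this network gives large Boolean intervals in the Bruhat order, of the kind discovered by Ellenberg, Libedinsky, Plaza, Simental and Williamson \cite{ELPSW}. We then link the many small computations into a single one, which produces a multiple of any given integer from its digits.

\subsection{Structure of this paper}

\begin{itemize}
\item Section \ref{background}: We recall intersection forms and the nil Hecke ring, and state the results about them that we use.
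\item Section \ref{networks}: We define networks, and prove that the value of a rigid network is an intersection form.
\item Section \ref{rigidity}: We show how to glue rigid networks, and construct the butterfly.
\item Section \ref{arithmetic}: We build a rigid network whose value is divisible by a prescribed integer.
\item Section \ref{consequences}: We deduce Theorems \ref{result1} and \ref{result2}.
\end{itemize}

\section{Intersection Forms and the Nil Hecke Ring}\label{background}

Let $W=S_N$, with simple reflections $S=\{s_1,\dots,s_{N-1}\}$, length function $\ell$ and Bruhat order $\le$. It acts on $R=\Z[x_1,\dots,x_N]$ by $w(x_i)=x_{w(i)}$. The simple roots are $\alpha_{s_i}=x_i-x_{i+1}$. We picture $w\in W$ as an arrangement of $N$ \textit{strands}, with strand $w(i)$ in position $i$. Then $ws_i$ is obtained by exchanging the strands in positions $i$ and $i+1$, and $ws_i>w$ if and only if $w(i)<w(i+1)$.

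\subsection{Subexpressions and intersection forms}

Let $\un w=(r_1,r_2,\dots)$ be an expression, not necessarily reduced. A \textit{subexpression} $\un e$ assigns $e_j\in\{0,1\}$ to each letter. Its \textit{stroll} is the sequence $w_j=r_1^{e_1}\cdots r_j^{e_j}$, and the last term is its \textit{end point}. Step $j$ is labelled $Ue_j$ if $w_{j-1}r_j>w_{j-1}$, and $De_j$ otherwise. The \textit{defect} of $\un e$ is $\#U0-\#D0$.

There is a unique subexpression with only the labels $U1$ and $D0$, which we call \textit{greedy}. Its end point is the Demazure product of $\un w$, which is greater than or equal to the end point of every subexpression.

Write $b_{\un w}=b_{r_1}b_{r_2}\cdots$ in the Hecke algebra, and ${}^0b_y=b_y$. For $y\in W$, the \textit{intersection form} $I_{\un w,y}$ of degree zero is the integer matrix obtained by pairing the degree zero light-leaves from $\un w$ to $y$, modulo lower terms. Its rows and columns are indexed by the subexpressions with end point $y$ and defect zero.

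\begin{thm}[{\cite[\S6]{EW}, \cite[\S3]{JW}}]\label{rank}
Let $p$ be a prime or zero, and expand $b_{\un w}$ in the $p$-canonical basis. The coefficient of $\pb_y$ is a Laurent polynomial whose constant term is the rank of $I_{\un w,y}$ over a field of characteristic $p$.
\end{thm}

\begin{cor}\label{criterion}
If $I_{\un w,y}$ is a $1\times1$ matrix $(C)$ with $C\neq0$, then every prime dividing $C$ is exceptional for $S_N$.
\end{cor}

\begin{proof}
For such a prime, $b_{\un w}$ has different coefficients in the two bases.
\end{proof}

\subsection{The nil Hecke ring}

Let $Q$ be the fraction field of $R$. The \textit{nil Hecke ring} is the subring of $Q\rtimes W$ generated by $R$ and the elements $\partial_s=\alpha_s^{-1}(1-s)$. For $g\in R$ we write $\partial_s(g)=(g-s(g))/\alpha_s$, and we write $\partial_s\cdot g$ for the product in the ring. We abbreviate $\partial_{s_i}$ to $\partial_i$. One has
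\begin{equation}\label{leibniz}
g\cdot\partial_s=\partial_s\cdot s(g)+\partial_s(g).
\end{equation}
The products $\partial_w$ along reduced expressions are well defined and form a left $R$-basis. The product $\partial_w\partial_s$ is $\partial_{ws}$ if $ws>w$, and zero otherwise. Each $\partial_w$ is a $Q$-linear combination of group elements $w'\le w$. The coefficient of $w$ itself is $\pm1/\Pi_w$, where $\Pi_w$ is the product of the roots $r_1\cdots r_{j-1}(\alpha_{r_j})$ along a reduced expression of $w$.

\begin{thm}[{\cite[Thm.~5.1]{HW}}]\label{HWformula}
Let $\un e$ be a subexpression of $\un w=(r_1,r_2,\dots)$ with end point $y$ and no label $D1$. Put $F_j=\alpha_{r_j}$ if step $j$ is labelled $U0$, and $F_j=\partial_{r_j}$ otherwise. Then the pairing of the light-leaf of $\un e$ with itself is the coefficient of $\partial_y$ in $F_1F_2\cdots$.
\end{thm}

For $J\subset S$, let $w_J$ be the longest element of $W_J$. If $t\in J$ then $\partial_{w_J}\partial_t=0$, so (\ref{leibniz}) gives the \textit{wall relation}
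\begin{equation}\label{wall}
\partial_{w_J}\cdot g\cdot\partial_t=\partial_{w_J}\cdot\partial_t(g)\qquad(g\in R,\ t\in J).
\end{equation}
The element $\partial_{w_J}$ will play the part of the wall.

\section{Networks}\label{networks}

\subsection{Networks and their coset strolls}

\begin{defn}
A \textit{network} consists of a finite set of \textit{blocks} $v$ with \textit{sizes} $n_v\ge1$, an \textit{initial order} on the blocks, and a finite sequence of moves. The blocks stand side by side, starting in the initial order. There are three kinds of move.
\begin{itemize}
\item A \textit{crossing}, in which two neighbouring blocks change places.
\item A \textit{contact} between two neighbouring blocks, which stay where they are.
\item An \textit{internal move} $(v,i)$, where $1\le i<n_v$.
\end{itemize}
The two blocks in a crossing or a contact must still be in their initial relative order. The \textit{total size} of the network is $N=\sum_v n_v$.
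\end{defn}

At each moment a block $v$ occupies $n_v$ consecutive positions in $\{1,\dots,N\}$, which we call its \textit{place}. The strands of $v$ are those in its initial place, and we denote the corresponding variables by $x_{v,1},\dots,x_{v,n_v}$. Let $W_J=\prod_vS_{n_v}$ be the parabolic subgroup preserving the initial places.

We obtain an expression $\un w=(r_1,r_2,\dots)$ by writing down letters for the moves in turn.
\begin{itemize}
\item A crossing of $v$ and $v'$ gives a reduced expression, of length $n_vn_{v'}$, for the permutation which exchanges the two blocks and keeps the order within each.
\item A contact gives the simple reflection exchanging the last position of the left block with the first position of the right block.
\item An internal move $(v,i)$ gives the simple reflection exchanging the $i$-th and $(i+1)$-st positions in the current place of $v$.
\end{itemize}
We speak of crossing letters, contact letters and internal letters.

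Let $z_j$ be the product of the crossing letters among $r_1,\dots,r_j$, and let $z$ be the product of all crossing letters. No two blocks cross twice, so these products are reduced. No two strands of one block are exchanged, so $z_j$ is minimal in $W_Jz_j$. If $r_j$ is the letter of an internal move $(v,i)$, then
\begin{equation}\label{slide}
z_{j-1}r_j=t_jz_{j-1},\qquad z_{j-1}(\alpha_{r_j})=\alpha_{t_j}=x_{v,i}-x_{v,i+1},
\end{equation}
for a simple reflection $t_j\in J$. If $r_j$ is the letter of a contact with $v$ on the left and $v'$ on the right, then
\begin{equation}\label{contact}
z_{j-1}(\alpha_{r_j})=x_{v,n_v}-x_{v',1}.
\end{equation}
In the terminology of \cite{Fell}, $(z_j)$ is a coset stroll in which crossing, contact and internal letters are labelled $U1$, $U0$ and $X1$ respectively.

\begin{defn}\label{value}
Start from the polynomial $1$ and read the moves in order. At a contact, multiply by the root (\ref{contact}). At an internal move, apply the operator $\partial_{t_j}$ from (\ref{slide}). At a crossing, do nothing. The \textit{value} of the network is the constant term of the final polynomial.
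\end{defn}

All these operations are homogeneous. So if the value is non-zero, there are as many contacts as internal moves, and the final polynomial is equal to the value.

\begin{defn}
A network is \textit{rigid} if every subexpression of $\un w$ with end point in $W_Jz$ is $1$ on all crossing letters and $0$ on all contact letters.
\end{defn}

Note that the end point lies in $W_Jz$ exactly when, for each block $v$, the strands of $v$ finish in the final place of $v$.

\subsection{The intersection form of a rigid network}

\begin{thm}\label{form}
Take a rigid network with value $C\ne0$. Let $\un w_J$ be a reduced expression for $w_J$, and put $\un w'=(\un w_J,\un w)$ and $y=w_Jz$. Then $I_{\un w',y}$ is the $1\times1$ matrix $(\pm C)$.
\end{thm}

\begin{proof}
Let $l$ be the number of contacts, which is also the number of internal moves.

\textit{Step 1: the size of the matrix.} Let $\un e$ be a subexpression of $\un w'$ with end point $y$. Its restriction to $\un w$ ends in $W_Jz$, so it is $1$ on crossing letters and $0$ on contact letters. By (\ref{slide}), its stroll after $j$ letters of $\un w$ has the form $uz_j$ with $u\in W_J$.

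A crossing letter or a contact letter meets two strands from blocks which have not previously crossed, with the smaller strand on the left. So these letters are labelled $U1$ and $U0$ respectively. At an internal letter we have $uz_{j-1}r_j=ut_jz_{j-1}$, and this is an ascent if and only if $ut_j>u$. Hence the letters of $\un w_J$ and the internal letters have the same labels as in the corresponding subexpression of $(\un w_J,t_{j_1},\dots,t_{j_l})$, where $j_1<\dots<j_l$ index the internal letters. That subexpression ends at $w_J$. Counting labels on these letters only, we get
\[
\#U1-\#D1=\ell(w_J),\qquad \#U1+\#D1+\#U0+\#D0=\ell(w_J)+l.
\]
So $\#U0-\#D0=2(\#U0+\#D1)-l$. The contacts add $l$, and therefore $\un e$ has defect $2(\#U0+\#D1)$.

This vanishes for exactly one subexpression $\un e$. It is $U1$ on $\un w_J$ and on the crossing letters, $U0$ on the contact letters, and $D0$ on the internal letters. Thus $I_{\un w',y}$ has size $1\times1$.

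\textit{Step 2: reduction to one group element.} By Theorem \ref{HWformula}, the entry is the coefficient $c$ of $\partial_y$ in
\[
F=\partial_{w_J}F_1F_2\cdots,
\]
where $F_j=\alpha_{r_j}$ for contact letters and $F_j=\partial_{r_j}$ for the other letters of $\un w$. After the contact letters are deleted from $\un w'$, the subexpression $\un e$ becomes greedy. So by (\ref{leibniz}), only elements $\partial_{y'}$ with $y'\le y$ occur in $F$. It follows that the coefficient of the group element $y$ in $F\in Q\rtimes W$ is $\pm c/\Pi_y$.

Now write $\partial_{r_j}=\alpha_{r_j}^{-1}-\alpha_{r_j}^{-1}r_j$ for each crossing letter, and expand. By rigidity, a term which takes the first summand at some crossing letter does not involve the group element $y$. So we may replace $F$ by the product $F'$ in which every crossing letter contributes $-\alpha_{r_j}^{-1}r_j$.

\textit{Step 3: sliding into the wall.} Move the group elements contributed by the crossing letters to the right end of $F'$. This conjugates the $j$-th factor by $z_{j-1}$. An internal letter now contributes $\partial_{t_j}$, and a contact letter contributes the root (\ref{contact}). The letters of a crossing of $v$ and $v'$ together contribute
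\[
\pm\prod_{i,i'}(x_{v,i}-x_{v',i'})^{-1}.
\]
This is $W_J$-invariant, so it commutes with $\partial_{w_J}$ and with all the other conjugated factors. The product of these contributions is $\pm\Pi_z^{-1}$. Hence
\[
F'=\pm\Pi_z^{-1}\,\partial_{w_J}\cdot Y_1\cdots Y_{2l}\cdot z,
\]
where the $Y_i$ are the roots and operators of Definition \ref{value}, in order. Applying the wall relation (\ref{wall}) from left to right carries out exactly the computation in that definition. So
\[
F'=\pm C\,\Pi_z^{-1}\,\partial_{w_J}\cdot z .
\]
The coefficient of $y$ here is $\pm C/(\Pi_z\Pi_{w_J})$. Since $\Pi_y=\Pi_{w_J}\,w_J(\Pi_z)=\Pi_{w_J}\Pi_z$, we conclude that $c=\pm C$.
\end{proof}

\section{Rigidity}\label{rigidity}

A \textit{line} is a network with no crossings and with at most one contact between any two blocks. Its internal moves are arbitrary.

\begin{lem}\label{line}
Every line is rigid.
\end{lem}

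\begin{proof}
Here $z=1$, and a contact letter $s_i$ occurs only once in $\un w$. If a subexpression is $1$ on this letter, then a strand passes from position $i$ to position $i+1$ and never returns to a position $\le i$. So it does not finish in the place of its own block.
\end{proof}

\begin{lem}\label{glue}
Put a set of blocks in distinct cells of a rectangular array, some cells of which may be empty. Suppose we are given a line on each column, ordered from top to bottom, and a rigid network on each row, with initial order from left to right. Then there is a rigid network on all the blocks with the following properties.
\begin{enumerate}
\item[(a)] Its initial order lists the columns from left to right, each from top to bottom.
\item[(b)] Its contacts and internal moves are those of the column lines followed by those of the row networks.
\end{enumerate}
\end{lem}

\begin{proof}
The network has three stages. First we run the lines on the columns. Next we sort the blocks by crossings, so that they are listed row by row from the top, each row from left to right. Finally we run the networks on the rows.

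Call two blocks \textit{inverted} if one lies strictly to the left of and strictly below the other in the array. These are the pairs on which the two listings disagree. We sort by crossing each inverted pair once and no other pair. Blocks in a common row are not inverted, so they begin the third stage in their initial relative order. Thus we have defined a network.

Take a subexpression with end point in $W_Jz$, and a strand of a block $v$. The first stage moves strands only within columns, and the third only within rows. So the strand begins the second stage among the positions of the column of $v$, and ends that stage among the positions of the row of $v$. In particular, any two strands from inverted blocks change their relative order during the second stage. The number of such pairs of strands is the number of letters in that stage, and each letter changes the order of at most one pair. So the subexpression is $1$ on all of these letters.

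The second stage therefore carries the place of each block to the new place of the same block. Only one block lies in both the column and the row of $v$. So our strand is in the place of $v$ both at the end of the first stage and at the start of the third. Hence the restriction of the subexpression to each column or row network ends in the coset required by the definition of rigidity. Those networks are rigid, which completes the proof.
\end{proof}

Iterating this gives the butterfly. Let the blocks be the vertices $v=(v_1,\dots,v_m)$ of the cube $\{0,1\}^m$, with arbitrary sizes. An \textit{edge in direction $j$} is a pair of vertices differing only in coordinate $j$. We order it so that the vertex with $v_j=0$ is on the left.

\begin{prop}\label{cube}
Choose a line on every edge of the cube. There is a rigid network on $\{0,1\}^m$, with lexicographic initial order, whose contacts and internal moves are those of the chosen lines. Each block goes through its $m$ lines in the order $j=m,m-1,\dots,1$.
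\end{prop}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Form an array whose top row is $\{v_m=0\}$ and whose bottom row is $\{v_m=1\}$, each in lexicographic order. The columns are the edges in direction $m$, and the rows carry rigid networks by induction. Now apply Lemma \ref{glue}.
\end{proof}

\begin{exmp}\label{square}
Take $m=2$ and four blocks of size $2$. Make a contact along each edge, and finish with one internal move in each block. Then $N=8$ and
\[
\un w=(s_2,s_6,\ s_4,s_3,s_5,s_4,\ s_2,s_6,\ s_1,s_3,s_5,s_7).
\]
The value is
\[
\partial_7\partial_5\partial_3\partial_1\bigl((x_2-x_3)(x_6-x_7)(x_2-x_5)(x_4-x_7)\bigr)=2.
\]
So $2$ is exceptional for $S_8$, as Braden first showed in the appendix to \cite{Wil12}.
\end{exmp}

\section{Arithmetic with Networks}\label{arithmetic}

\subsection{Assignments}

An \textit{assignment} gives each contact to one of its two blocks. Given an assignment, we define the \textit{weight} of a block $v$ as follows. Write $x_i=x_{v,i}$ and $n=n_v$. Start from $1$ and go through the moves involving $v$ in order.
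\begin{itemize}
\item At a contact given to $v$, multiply by $x_1$ if the other block is on the left, and by $-x_n$ if it is on the right.
\item At an internal move $(v,i)$, apply $\partial_i$.
\end{itemize}
The weight is the constant term of the result. It is zero unless the number of contacts that $v$ receives is the number of its internal moves.

\begin{lem}\label{assignments}
Up to an overall sign, the value of a network is the sum over all assignments of the product of the weights of the blocks.
\end{lem}

\begin{proof}
Write each root (\ref{contact}) as $-\bigl((-x_{v,n_v})+x_{v',1}\bigr)$ and expand. The Demazure operators of one block are linear over the variables of the others. So each term is a product of polynomials, one for each block.
\end{proof}

We use four kinds of block. The first three are simple.
\begin{itemize}
\item A \textit{source} has size $1$ and no internal moves. It must receive no contact, and then has weight $1$.
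\item A \textit{relay} has size $2$, and applies $\partial_1$ after all its contacts. It must receive exactly one contact, and then has weight $1$, since $\partial_1(x_1)=\partial_1(-x_2)=1$.
\item A \textit{collector} has size $3$ and at most one contact on its right. It applies $\partial_1$ and then $\partial_2$ after all its contacts. It must receive exactly two contacts, and then has weight $1$, since $\partial_2\partial_1(x_1^2)=\partial_2\partial_1(-x_1x_3)=1$.
\end{itemize}

\subsection{Multipliers}

The fourth kind of block has size $5$. On $\Z[x_1,\dots,x_5]$ define operators
\[
P_k(f)=\partial_k\cdots\partial_2\partial_1(x_1^kf),\qquad k=1,2,3.
\]
A block performs $P_k$ by making $k$ contacts with sources on its left, followed by $k$ internal moves. The \textit{cost} of a composite of these operators is the sum of their indices. Put $\omega_j=x_1+\dots+x_j$, with $\omega_0=0$.

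\begin{lem}\label{Pk}
The operator $P_k$ fixes $x_5$, and it fixes $\omega_j$ for $j>k$. For $1\le j\le k$ we have $P_k(\omega_j)=\omega_{j-1}+\omega_{k+1}$.
\end{lem}

\begin{proof}
Let $h_a^{(j)}$ be the complete symmetric polynomial of degree $a$ in $x_1,\dots,x_j$. Then $\partial_j(h_a^{(j)})=h_{a-1}^{(j+1)}$. So $P_k(1)=1$, and $P_k$ fixes every polynomial invariant under $s_1,\dots,s_k$. This proves the first sentence.

For $j\le k$, applying $\partial_{j-1}\cdots\partial_1$ to $x_1^k\omega_j$ gives $\omega_jh^{(j)}_{k-j+1}$. Applying $\partial_j$ to this gives
\[
h^{(j)}_{k-j+1}+(\omega_{j-1}+x_{j+1})h^{(j+1)}_{k-j}=h^{(j+1)}_{k-j+1}+\omega_{j-1}h^{(j+1)}_{k-j}.
\]
The remaining operators $\partial_k\cdots\partial_{j+1}$ send this to $\omega_{k+1}+\omega_{j-1}$.
\end{proof}

\begin{lem}\label{program}
Let $k\ge1$ and $0\le a\le2^k$. There is a composite $P$ of the operators $P_1,P_2,P_3$, of cost at most $11k+1$, such that
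\[
\partial_4P(x_1)=a,\qquad \partial_4P(-x_5)=1.
\]
\end{lem}

\begin{proof}
The second equation holds for every composite. Put $E=P_1P_3$ and $D=P_3P_2P_2$, which have costs $4$ and $7$. By Lemma \ref{Pk} both fix $\omega_4$, and
\[
E(\omega_2)=\omega_2+\omega_4,\qquad D(\omega_2)=2\omega_2+2\omega_4.
\]
For a word $\Theta$ in $E$ and $D$, put $\nu(\Theta)=\partial_4\Theta(\omega_2)$. Then
\[
\nu(\mathrm{id})=0,\qquad \nu(\Theta E)=\nu(\Theta)+1,\qquad \nu(\Theta D)=2\nu(\Theta)+2.
\]
So the numbers $0,1,2$ are values of $\nu$ at cost at most $7$. Any $a\ge3$ is $2a'+2$ or $2a'+3$ with $0\le a'<a/2$, and passing from $a'$ to $a$ costs at most $11$. By induction on $k$, we get $a=\nu(\Theta)$ for some $\Theta$ of cost at most $11k$. Since $P_1(x_1)=\omega_2$, we can take $P=\Theta P_1$.
\end{proof}

An \textit{$a$-multiplier} is a block of size $5$ which begins with two \textit{main contacts}, one on its left and one on its right. It then performs the operator $P$ of Lemma \ref{program}, and finally applies $\partial_4$. In an assignment with non-zero product of weights, it receives all its contacts with sources. It must therefore receive exactly one main contact. Its weight is $a$ if this is the left one, and $1$ if it is the right one.

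\subsection{The main network}

\begin{prop}\label{main network}
Let $k\ge1$, $m\ge44k+2$ and $q=2^{m-3}$. Take integers $a_j,b_j\in[1,2^{2k}]$ for $1\le j<q$. There is a rigid network of total size at most $27q$ with value
\begin{equation}\label{sum}
\pm\sum_{i=1}^{q}a_1\cdots a_{i-1}\,b_i\cdots b_{q-1}.
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1: the cube.} At least $2^{m-1}$ vertices of $\{0,1\}^m$ have $m/2$ or more coordinates equal to $1$. Among these, at least $2^{m-2}=2q$ have coordinate sums of the same parity. Choose $2(q-1)$ vertices from this class, and call them
\[
M_1,M_1',M_2,M_2',\dots,M_{q-1},M_{q-1}'
\]
in lexicographic order. We make $M_j$ an $a_j$-multiplier and $M_j'$ a $b_j$-multiplier. All other vertices are sources.

By parity, every neighbour of a multiplier in the cube is a source. A multiplier is the right-hand vertex of at least $m/2\ge22k+1$ edges, and by Lemma \ref{program} it needs at most $22k+1$ contacts with sources. We put these contacts on distinct edges of this kind, taking the directions in decreasing order. The internal moves that follow a contact are put on the same edge, after it. Proposition \ref{cube} now gives a rigid network on the cube. It contains all the moves of the multipliers except their main contacts.

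\textit{Step 2: the array.} We form an array with four rows, the second of which is the cube in lexicographic order. Each source has a column to itself. For $1\le j<q$, the columns of $M_j$ and $M_j'$ are, from top to bottom,
\[
(A_j,M_j,B_j,G_j)\qquad\text{and}\qquad(A_j',M_j',B_j').
\]
We add a last column with $B_q$ and $G_q$ in rows three and four. In every column, consecutive blocks have a contact. For $1\le j<q$, rows one, three and four have the contacts $A_jA_j'$, $B_j'B_{j+1}$ and $G_jG_{j+1}$ respectively. If we leave out the sources, the pattern of contacts is as follows (drawn for $q=3$).
\[
\begin{tikzcd}[sep=small]
A_1\arrow[r,dash]\arrow[d,dash] & A_1'\arrow[d,dash] & A_2\arrow[r,dash]\arrow[d,dash] & A_2'\arrow[d,dash] & \\
M_1\arrow[d,dash] & M_1'\arrow[d,dash] & M_2\arrow[d,dash] & M_2'\arrow[d,dash] & \\
B_1\arrow[d,dash] & B_1'\arrow[r,dash] & B_2\arrow[d,dash] & B_2'\arrow[r,dash] & B_3\arrow[d,dash]\\
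G_1\arrow[rr,dash] & & G_2\arrow[rr,dash] & & G_3
\end{tikzcd}
\]
The blocks $G_2,\dots,G_{q-1}$ are collectors. The blocks $G_1$ and $G_q$, and all blocks in rows one and three, are relays. Their internal moves come at the end of the lines on their rows.

Lemmas \ref{line} and \ref{glue} give a rigid network. The column contacts come first, and in such a contact the upper block is on the left. So the column contacts of a multiplier serve as its main contacts, and each collector has only one contact on its right, as required. The four rows have total sizes at most $4q$, $16q$, $4q$ and $3q$, which sum to $27q$.

\textit{Step 3: the value.} Consider an assignment whose product of weights is non-zero, and ignore the contacts with sources. Every block on the path
\[
B_1,\,M_1,\,A_1,\,A_1',\,M_1',\,B_1',\,B_2,\,M_2,\,\dots,\,B_{q-1}',\,B_q
\]
receives exactly one contact. A path has one more vertex than it has edges. So exactly one of the contacts $B_iG_i$ is given to $B_i$. Each contact along the path must then be given to the end further from $B_i$.

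Every $G_j$ receives all of its contacts but one. So $G_i$ receives all its contacts in row four, and each other $G_j$ misses exactly one of them. This forces each contact in row four to be given to the end nearer to $G_i$. Conversely, for each $i$ these rules define an assignment in which every block receives the right number of contacts.

In this assignment, if $j<i$ then $M_j$ receives its left main contact and $M_j'$ its right one. Their weights are $a_j$ and $1$. If $j\ge i$ the sides are reversed, and the weights are $1$ and $b_j$. All other weights are $1$. Lemma \ref{assignments} now gives (\ref{sum}).
\end{proof}

\begin{thm}\label{divisible}
Let $N\ge2^{48}$, and let $L\le T(N)$ be a positive integer. There are an expression $\un w'$ in $S_N$ and an element $y\in S_N$ such that $I_{\un w',y}$ is a $1\times1$ matrix whose entry is a non-zero multiple of $L$.
\end{thm}

\begin{proof}
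Put
\[
m=\lfloor\log_2N\rfloor-2,\qquad k=\Bigl\lfloor\frac{m-2}{44}\Bigr\rfloor,\qquad q=2^{m-3},\qquad K=2^k.
\]
Then $k\ge1$ and $m\ge44k+2$. We also have $N/64<q\le N/32$ and $k\ge(m-45)/44>(\log_2N-48)/44$. Therefore $27q\le N$ and $K^q\ge T(N)\ge L$.

The sums $\sum_{i=1}^qd_iK^{i-1}$ with $1\le d_i\le K$ run through $K^q$ consecutive positive integers. Choose the $d_i$ so that the sum is divisible by $L$. Apply Proposition \ref{main network} with $a_j=Kd_{j+1}$ and $b_j=d_j$, which lie in $[1,2^{2k}]$. The $i$-th term of (\ref{sum}) is $d_iK^{i-1}\cdot d_2d_3\cdots d_{q-1}$. So we obtain a rigid network with value
\[
\pm\,d_2d_3\cdots d_{q-1}\sum_{i=1}^qd_iK^{i-1},
\]
a non-zero multiple of $L$. Add sources without contacts at the right-hand end to bring the total size up to $N$. This changes neither the expression nor the value. The result now follows from Theorem \ref{form}.
\end{proof}

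\section{Consequences of the Main Theorem}\label{consequences}

\noindent\textit{Proof of Theorem \ref{result1}.} Apply Theorem \ref{divisible} with $L=p$, and then Corollary \ref{criterion}. \hfill$\square$

\medskip

To pass to algebraic groups we use Soergel's description of the part of Lusztig's conjecture concerning the weights around the Steinberg weight.

\begin{thm}[\cite{Soe}; see also {\cite[\S1]{Wil17}}]\label{soergel}
Let $p\ge2N$. If Lusztig's conjecture holds for $SL_N$ in characteristic $p$, then $\pb_w=b_w$ for all $w\in S_N$.
\end{thm}

\noindent Soergel needs only $p>N$. We assume $p\ge2N$ so that the weights in question lie in the Jantzen region, where the conjecture was originally stated.

\medskip

\noindent\textit{Proof of Theorem \ref{result2}.} The first assertion follows from Theorems \ref{result1} and \ref{soergel}. Fix $c>1$. The Coxeter number of $SL_N$ is $N$, and for large $N$ we have $T(N)/2>\max(c^N,2N)$. By Bertrand's postulate there is a prime $p$ with $T(N)/2<p\le T(N)$. The conjecture fails for $SL_N$ in this characteristic, although $p>c^N$. \hfill$\square$

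\begin{cor}
For every sufficiently large prime $p$, there is an integer $N\le6000\log p/\log\log p$ such that $p$ is exceptional for $S_N$ and Lusztig's conjecture fails for $SL_N$ in characteristic $p$.
\end{cor}

\begin{proof}
Take $N=\lfloor6000\log p/\log\log p\rfloor$. Then $N\log N\sim6000\log p$. So for large $p$ we have $2N\le p\le N^{N/3000}\le T(N)$, and both main theorems apply.
\end{proof}

\begin{rem}
The form $I_{\un w',y}$ depends only on the Cartan matrix of the simple reflections occurring in $\un w'$. A root system of type $B_N$, $C_N$ or $D_N$ has a parabolic subsystem of type $A_{N-1}$. So Theorem \ref{result1} holds in these types too, with the same bound $T(N)$.
\end{rem}

\end{document}
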